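# Convex bodies with a Riesz basis of exponentials are symmetric polytopes with symmetric facets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^d$ be a finite union of convex bodies. We prove that if $L^2(\Omega)$ has a Riesz basis of exponentials, then $\Omega$ is a polytope and is equidecomposable to a cube by translations. In particular, a convex body with such a basis is a centrally symmetric polytope with centrally symmetric facets. With known existence theorems, this settles the Riesz basis problem for all convex bodies in dimensions two and three, and for all rational polytopes in every dimension.

## 1. Introduction

Let $d\ge2$ and $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. A bounded measurable set $\Omega\subset\mathbb R^d$ is *Riesz spectral* if, for some $\Lambda\subset\mathbb R^d$, the synthesis map $(c_\lambda)\mapsto\sum c_\lambda e_\lambda$ is an isomorphism of $\ell^2(\Lambda)$ onto $L^2(\Omega)$.

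A *convex body* is a compact convex set with nonempty interior. A *polytope* is a finite union of $d$-dimensional simplices. A *zonotope* is a centrally symmetric convex polytope whose faces of all dimensions are centrally symmetric.

### Previous results

Debernardi and Lev [2] proved that zonotopes are Riesz spectral. So are finite unions of axis-parallel boxes (Kozma–Nitzan [10]). So are bounded sets of positive measure that multi-tile with a lattice, meaning that their lattice translates cover almost every point the same number of times (Grepstad–Lev [6], Kolountzakis [9]).

The first set that is not Riesz spectral was found by Kozma, Nitzan and Olevskii [11], on the line. Lee [12] recently generalized their example. In September 2026, Ortega-Cerdà [16] and Wan [20] independently proved that balls and triangles are not Riesz spectral. They also excluded the following sets.

* Ortega-Cerdà: convex bodies with $C^2$ boundary, by a criterion on overlaps of the boundary with its translates, and convex polygons having an edge parallel to no other edge.
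* Wan: convex polytopes having a facet parallel to no other facet, finite unions of balls, separated finite unions of spherical shells, and products of these with other sets.

These theorems leave open, for example, a hexagon whose opposite sides are parallel but unequal, a symmetric convex "polygon" with infinitely many sides, and the regular octahedron, dodecahedron and icosahedron.

### New results

Let $u_1,\dots,u_m$ be orthonormal, with $1\le m\le d-1$. For a $d$-dimensional convex polytope $P$ put
$$
H_{u_1,\dots,u_m}(P)=\sum\sigma_1\cdots\sigma_m\operatorname{vol}_{d-m}(G_m).\tag{1}
$$
The sum runs over all chains $P=G_0\supset G_1\supset\dots\supset G_m$ in which $G_j$ is a facet of $G_{j-1}$ whose outer unit normal, within the affine hull of $G_{j-1}$, is $\sigma_ju_j$ with $\sigma_j=\pm1$. For a general polytope, sum (1) over a dissection into convex polytopes. The result does not depend on the dissection.

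These are the classical *Hadwiger functionals*. Two polytopes are *equidecomposable by translations* if one can be cut into finitely many polytopes whose translates form a dissection of the other. By a theorem of Jessen–Thorup [7] and Sah [18], this happens exactly when they have the same volume and the same Hadwiger functionals. All the functionals (1) vanish on a cube.

**Theorem 1.** *Let $\Omega\subset\mathbb R^d$ be a finite union of convex bodies, possibly overlapping. If $\Omega$ is Riesz spectral, then*

*(a) $\Omega$ is a polytope;*

*(b) all Hadwiger functionals of $\Omega$ vanish, so $\Omega$ is equidecomposable by translations to a cube.*

**Corollary 2.** *In every dimension, a Riesz spectral convex body is a centrally symmetric polytope with centrally symmetric facets. A convex body in $\mathbb R^2$ or $\mathbb R^3$ is Riesz spectral if and only if it is a zonotope.*

In the plane, the Riesz spectral convex bodies are thus exactly the centrally symmetric polygons.

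**Corollary 3.** *Let $\Omega\subset\mathbb R^d$ be a polytope that can be dissected into convex polytopes with rational vertices. The following are equivalent:*

*(i) $\Omega$ is Riesz spectral;*

*(ii) all Hadwiger functionals of $\Omega$ vanish;*

*(iii) $\Omega$ multi-tiles with a lattice.*

*If $\Omega$ is also convex, these hold if and only if $\Omega$ and all its facets are centrally symmetric.*

For $d\ge4$ we do not prove that the condition in Corollary 2 is sufficient in general. It is sufficient for zonotopes and for rational polytopes, but the regular 120-cell, for instance, remains undecided.

For *orthogonal* bases, the necessary conditions on convex bodies and on polytopes were known; see Greenfeld–Lev [5], Lev–Liu [14] and Lev–Matolcsi [15]. Those proofs rest on exact identities that Riesz bases do not satisfy.

### Method

As in [11, 20], we use that one frequency set serves all translates of $\Omega$. The final contradiction in part (a), obtained from two nested spectral subspaces and an atom of a spectral measure, is Ortega-Cerdà's idea [16]. We replace his stationary construction by the extension of a state, and we take iterated limits along flags, which requires no boundary regularity. The geometry is related to Klee's characterization of polytopes by their cones [8].

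Part (b) needs a different idea, since it compares the sizes of faces of every codimension. We realize each Hadwiger functional as an iterated index in operator $K$-theory. Only the basic properties of $K_0$, including split exactness, are used; see [17].

## 2. Reduction to the torus

Assume that $\Omega$ satisfies the hypotheses of Theorem 1, with frequency set $\Lambda$ and synthesis operator $T$. We first make the frequencies integers by a standard rounding argument (cf. [12]).

Suppose $\Omega\subset[-R,R]^d$. For $\lambda\in\Lambda$, let $\lambda'$ be a nearest point of $\rho\mathbb Z^d$, and let $T'$ be the synthesis operator of $(e_{\lambda'})_{\lambda\in\Lambda}$. Expanding $e_{\lambda'-\lambda}(x)$ in powers of $x$ gives
$$
\|T'-T\|\le\|T\|\,(e^{\pi dR\rho}-1).
$$
For small $\rho$ the operator $T'$ is therefore invertible. Then the integer points $\lambda'/\rho$ are distinct and give a Riesz basis on $\rho\Omega$. The conclusions of Theorem 1 are invariant under dilation, so we may assume
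$$
\Lambda\subset\mathbb Z^d,\qquad \Omega\subset\{|x|\le r/4\},\qquad r:=\frac1{10d}.
$$

We identify sets of diameter less than $1$ with their images in $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and bounded functions with multiplication operators on $L^2(\mathbb T^d)$.

Let $Q$ be the orthogonal projection onto the closed span of $\{e_n:n\in\Lambda\}$ in $L^2(\mathbb T^d)$. The Riesz basis property says that $1_\Omega:\operatorname{Ran}Q\to\operatorname{Ran}1_\Omega$ is invertible. Hence so is its adjoint $Q:\operatorname{Ran}1_\Omega\to\operatorname{Ran}Q$. Since $Q$ commutes with translations, there is $c>0$ such that
$$
Q\,1_{\Omega+t}\,Q\ge cQ,\qquad 1_{\Omega+t}\,Q\,1_{\Omega+t}\ge c\,1_{\Omega+t}\qquad\text{for all }t.\tag{2}
$$

## 3. Proof of Theorem 1(a)

Write $\Omega=\bigcup_iK_i$, a finite union of convex bodies, and let $\Omega^\circ$ be its interior.

### 3.1. A spectral measure with an atom

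Fix $p\in\Omega$. By the Hahn–Banach theorem, the state $f\mapsto f(p)$ of $C(\mathbb T^d)$ extends to a state of the algebra of all bounded operators on $L^2(\mathbb T^d)$. Let $\pi$ be the associated GNS representation, with cyclic unit vector $\xi$.

Put $M=\pi(Q)$, and let $E$ be the projection-valued Borel measure on $\mathbb T^d$ with $\pi(f)=\int f\,dE$ for continuous $f$. The measure $\langle E(\cdot)\xi,\xi\rangle$ is the unit mass at $p$, so
$$
E(\{p\})\xi=\xi .
$$
Call a Borel set $A$ *spanning* if $ME(A)M\ge cM$, and *independent* if $E(A)ME(A)\ge cE(A)$.

**Lemma 4.**

1. *Both classes are closed under pointwise limits of sequences of indicator functions. Borel subsets of independent sets are independent.*
2. *Every translate of $\Omega$ is spanning, and every translate of $\Omega^\circ$ is independent.*
3. *If $B$ is spanning and $B\cup\{p\}$ is independent, then $p\in B$.*

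*Proof.* 1. Bounded pointwise convergence of Borel functions gives strong convergence of their integrals against $E$. Both inequalities survive bounded strong limits. For a subset $A'\subset A$, multiply the second inequality on both sides by $E(A')$.

2. Since $\Omega$ is closed, there are continuous $f_k\downarrow1_{\Omega+t}$. By (2), $Qf_kQ\ge cQ$. There are also continuous $g_k\ge0$ with $g_k\uparrow1_{\Omega^\circ+t}$. By (2), $g_kQg_k\ge cg_k^2$. Apply $\pi$ to both inequalities and let $k\to\infty$.

3. The operator $ME(B)M$ is invertible on $\operatorname{Ran}M$, so $M\xi=ME(B)z$ for some vector $z$. The vector $w=\xi-E(B)z$ lies in the range of $E(B\cup\{p\})$ and satisfies $Mw=0$. Independence gives $w=0$. If $p\notin B$, however, then $E(\{p\})w=\xi\ne0$. ∎

### 3.2. Flag simplices

For an ordered orthonormal basis $u=(u_1,\dots,u_d)$ and $\delta>0$, let
$$
S(u,\delta)=\Big\{\sum_{j=1}^dt_ju_j:\ 0\le t_j\le\delta\,t_{j-1}\ \ (1\le j\le d)\Big\},\qquad t_0:=1 .
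$$
This is a $d$-dimensional simplex with a vertex at $0$. It shrinks as $\delta$ decreases.

**Lemma 5.** *For every $p\in\Omega$ and every $u$, there is $\delta>0$ such that $p+S(u,\delta)$ is either contained in $\Omega$ or disjoint from $\Omega^\circ$.*

*Proof.* We use the construction of §3.1 at the point $p$.

For a convex Borel set $C\subset\mathbb R^d$ and a vector $v$, put
$$
C^v=\{y:\ y+v/k\in C\text{ for all large }k\in\mathbb N\}.
$$
This is a convex Borel subset of $\overline C$. Since every line meets $C$ in an interval, $1_{C-v/k}\to1_{C^v}$ pointwise.

Define $K_{i,d}=K_i$ and $K_{i,j-1}=(K_{i,j})^{u_j}$ for $j=d,\dots,1$. All these sets lie in $K_i$. Let $B_j=\bigcup_iK_{i,j}$. The union is finite, so $1_{B_j-u_j/k}\to1_{B_{j-1}}$ pointwise. Starting from $B_d=\Omega$, Lemma 4 shows inductively that every translate of every $B_j$ is spanning. In particular, $B:=B_0$ is spanning.

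We claim that
$$
y\in B\quad\Longrightarrow\quad y+S(u,\delta)\subset\Omega\ \text{ for some }\delta>0.\tag{3}
$$
Let $y_0=y\in K_{i,0}$. Choose successively $s_1,\dots,s_d>0$ with $y_j:=y_{j-1}+s_ju_j\in K_{i,j}$. Then $K_i$ contains
$$
\operatorname{conv}\{y_0,\dots,y_d\}=\Big\{y+\sum t_ju_j:\ 1\ge\frac{t_1}{s_1}\ge\dots\ge\frac{t_d}{s_d}\ge0\Big\}.
$$
This set contains $y+S(u,\delta)$ if $\delta\le\min_js_j/s_{j-1}$, where $s_0=1$. This proves (3).

Now suppose that $p+S(u,\delta)$ meets $\Omega^\circ$ for every $\delta>0$. As $\Omega^\circ$ is open, we can choose $h_k$ in the interior of $S(u,1/k)$ with $p+h_k\in\Omega^\circ$. By (3), each $y\in B$ also satisfies $y+h_k\in\Omega^\circ$ for all large $k$. Hence the independent sets
$$
(B\cup\{p\})\cap(\Omega^\circ-h_k)
$$
converge pointwise to $B\cup\{p\}$, which is therefore independent. Lemma 4 gives $p\in B$, and (3) gives the first alternative. ∎

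**Lemma 6.** *Assign an arbitrary number $\delta(u)>0$ to each ordered orthonormal basis $u$. Then finitely many of the simplices $S(u,\delta(u))$ cover a neighborhood of $0$.*

*Proof.* For orthonormal $u_1,\dots,u_j$, with $0\le j\le d$, let $W(u_1,\dots,u_j;\delta)$ be the set of points $\sum_{i\le j}t_iu_i+w$ such that
$$
0\le t_i\le\delta t_{i-1}\ \ (1\le i\le j),\qquad w\perp u_1,\dots,u_j,\qquad|w|\le\delta t_j .
$$
We show by downward induction on $j$ that, for some $\delta>0$, this set is covered by finitely many of the given simplices. The case $j=d$ is trivial, and the case $j=0$ is the lemma.

Let $j<d$. For each unit vector $v\perp u_1,\dots,u_j$, the induction hypothesis for $(u_1,\dots,u_j,v)$ supplies a number $\delta_v$. The open cones
$$
\{w:\ |w-(w\cdot v)v|<\delta_v\,w\cdot v\}
$$
cover the unit sphere of $\{u_1,\dots,u_j\}^\perp$. Choose a finite subcover and let $\delta$ be the least of the corresponding $\delta_v$. Setting $t_{j+1}=w\cdot v$ shows that $W(u_1,\dots,u_j;\delta)$ lies in the union of the finitely many sets $W(u_1,\dots,u_j,v;\delta_v)$. ∎

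By Lemmas 5 and 6 and compactness, $\Omega$ is covered by finitely many simplices, each contained in $\Omega$ or disjoint from $\Omega^\circ$. Those contained in $\Omega$ cover $\Omega^\circ$, and hence also its closure, which is $\Omega$. So $\Omega$ is their union. This proves Theorem 1(a). ∎

## 4. A trace and a transversality estimate

Let $\mathcal C$ be the $C^*$-algebra on $L^2(\mathbb T^d)$ generated by $L^\infty(\mathbb T^d)$ and the bounded operators that are diagonal in the basis $(e_n)_{n\in\mathbb Z^d}$. It contains $Q$ and all translations. Fix a translation-invariant mean on $\ell^\infty(\mathbb Z^d)$ and define a state on all bounded operators by
$$
\tau(a)=\operatorname*{mean}_{n}\ \langle ae_n,e_n\rangle .
$$
Then $\tau(f)=\int f$ for $f\in L^\infty(\mathbb T^d)$.

For every bounded $a$, the identity $\tau(ab)=\tau(ba)$ is clear when $b$ is diagonal. It follows from invariance of the mean when $b$ is multiplication by a character. It extends to all $b\in L^\infty$, because both sides are then bounded in modulus by $\|a\|\,\|b\|_{L^2}$. Thus $\tau$ is a tracial state on $\mathcal C$.

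The seminorm $\|a\|_2=\tau(a^*a)^{1/2}$ on $\mathcal C$ agrees with the $L^2$ norm on functions, and
$$
\|a^*\|_2=\|a\|_2,\qquad\|bab'\|_2\le\|b\|\,\|a\|_2\,\|b'\|,\qquad\|a\|_2\le\sup_n\|ae_n\|.\tag{4}
$$

From now on $k\to\infty$ is an integer parameter, and constants do not depend on $k$. A sequence $P=(P_k)$ of convex polytopes, possibly empty or degenerate, is *admissible* if $\operatorname{diam}P_k\le r$ for large $k$ and
$$
P_k=\{x:\ x\cdot\nu\le c_{\nu,k}\ \text{ for all }\nu\in N\},\tag{5}
$$
where the finite set $N$ of unit vectors does not depend on $k$. A *word* is a sequence $W=(W_k)$ given by a fixed finite product, each factor being $Q$ or $1_{P_k}$ for some admissible $P$.

Thin polytopes in independent directions have a small intersection. The next lemma says that inserting copies of $Q$ between their indicators costs only logarithms.

**Lemma 7.** *Let $\nu_1,\dots,\nu_s$ be linearly independent unit vectors, and let $\delta_i=k^{-b_i}$ with $b_i>0$. Suppose that for each $i$ the word $W$ has a factor $1_{P_k}$ whose width in the direction $\nu_i$ is $O(\delta_i)$. Then, for large $k$,*
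$$
\|W_k\|_2^2\le C(\log k)^C\,\delta_1\cdots\delta_s .
$$

*Proof.* Put $\eta=\delta_1\cdots\delta_s$. We may assume that all the polytopes occurring in $W_k$ are nonempty.

*Step 1: smoothing.* Let $h=\eta^{-1}1_{[0,\eta]}*1_{[0,1]}$ on $\mathbb R$. Then $0\le h\le1$, $h=0$ on $(-\infty,0]$, $h=1$ on $[\eta,1]$, and
$$
\|\widehat h\|_{L^1}\le\int\min\Big(1,\frac1{|t|}\Big)\min\Big(1,\frac1{\eta|t|}\Big)\,dt\le C\log k .
$$
For a factor of the form (5) we may take $c_{\nu,k}=\max_{x\in P_k}x\cdot\nu$. Set
$$
g(x)=\prod_{\nu\in N}h(c_{\nu,k}-x\cdot\nu).
$$
Then $0\le g\le1_{P_k}$ and $\|g-1_{P_k}\|_{L^2}^2\le C\eta$.

Moreover, $g=\int e_y\,d\mu(y)$ for a measure $\mu$ on $\mathbb R^d$ of total variation at most $\|\widehat h\|_{L^1}^{|N|}$. We have $g=\chi g$, where $\chi$ is a translate of a fixed function in $C_c^\infty(\mathbb R^d)$. Therefore
$$
\sum_{n\in\mathbb Z^d}|\widehat g(n)|\le\|\mu\|\,\sup_y\sum_{n\in\mathbb Z^d}|\widehat\chi(n-y)|\le C(\log k)^C.\tag{6}
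$$
Let $W'$ be obtained from $W_k$ by replacing each indicator with its function $g$. All factors are contractions, so (4) gives $\|W_k-W'\|_2\le C\eta^{1/2}$.

*Step 2: cutoffs for the thin factors.* The polytope that is thin in the direction $\nu_i$ lies in $x_i+T_i$, where $x_i$ is any of its points and $T_i$ is a box centered at $0$, with half-side $C\delta_i$ in the direction $\nu_i$ and the other half-sides equal to $r$. For large $k$ we have $4T_i\subset(-\frac12,\frac12)^d$. Put
$$
\varphi_i(x)=\frac{(1_{T_i}*1_{2T_i})(x-x_i)}{|T_i|},\qquad
\psi_i=\frac{1_{T_i}*1_{T_i}+1_{2T_i}*1_{2T_i}}{2|T_i|}.
$$
Then
$$
\varphi_i=1\ \text{ on }x_i+T_i,\qquad|\widehat{\varphi_i}|\le\widehat{\psi_i},\qquad0\le\psi_i\le2^d1_{4T_i}.
$$
In particular, we can insert $\varphi_i$ next to the corresponding factor $g$ without changing $W'$.

*Step 3: domination.* In the basis $(e_n)$, multiplication by $f$ has matrix $\widehat f(n'-n)$, while $Q$ is diagonal with entries $0$ or $1$. Hence $|\langle W'e_n,e_{n'}\rangle|\le\kappa(n'-n)$, where $\kappa$ is the convolution on $\mathbb Z^d$ of all the sequences $|\widehat g|$ and of $\widehat{\psi_1},\dots,\widehat{\psi_s}$. Convolution is commutative, so (4), (6), Young's inequality and Parseval's identity give
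$$
\|W'\|_2\le\|\kappa\|_{\ell^2}\le C(\log k)^C\,\|\psi_1\cdots\psi_s\|_{L^2}\le C(\log k)^C\,\Big|\bigcap_i4T_i\Big|^{1/2}.
$$
The intersection has volume $O(\eta)$, because the $\nu_i$ are linearly independent. ∎

## 5. Proof of Theorem 1(b)

Fix orthonormal vectors $u_1,\dots,u_m$, with $1\le m\le d-1$. Put $U_j=\operatorname{span}(u_1,\dots,u_j)$ and $U_0=\{0\}$. We use the scales
$$
\varepsilon_j=k^{-2^{m-j}}\quad(1\le j\le m),\qquad\Delta=\varepsilon_1\cdots\varepsilon_m .
$$
They satisfy $\varepsilon_j=k^{-1}\varepsilon_{j+1}\cdots\varepsilon_m$, and hence
$$
(\varepsilon_1\cdots\varepsilon_j)\,\varepsilon_j=\Delta/k.\tag{7}
$$

We will take successive differences under the translations by $\varepsilon_1u_1,\dots,\varepsilon_mu_m$, keeping at step $j$ only the faces with normal $\pm u_j$. This turns $1_\Omega$ into a function with integral $\Delta\cdot H_{u_1,\dots,u_m}(\Omega)$, and it annihilates $Q$. The task is to show that these operations are well defined on $K_0$, where $1_\Omega$ and $Q$ have the same class.

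### 5.1. Discarding negligible operators

Let $\mathcal L$ be the $C^*$-algebra of bounded sequences $(a_k)$ in $\mathcal C$. By (4),
$$
\mathcal N=\{(a_k)\in\mathcal L:\ \|a_k\|_2^2=o(\Delta)\}
$$
is a two-sided $*$-ideal. Let $\mathcal B=\mathcal L/\overline{\mathcal N}$, where the closure is taken in norm. Changing finitely many terms of a sequence does not change its image in $\mathcal B$.

**Lemma 8.** *Let $p_i=(p_{i,k})$ be finitely many projections in $\mathcal L$, and let $n_i\in\mathbb Z$. If $\sum n_i[p_i]=0$ in $K_0(\mathcal B)$, then $\sum n_i\tau(p_{i,k})=o(\Delta)$.*

*Proof.* Collect the positive and the negative terms into block diagonal projections $e,f$ in a matrix algebra $M_l(\mathcal L)$. After adding the same identity block to both, we may assume that their images in $M_l(\mathcal B)$ are Murray–von Neumann equivalent. Extend $\tau$ to matrices by summing over the diagonal. We must show that $\tau(e_k)-\tau(f_k)=o(\Delta)$.

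Lift the partial isometry to an element $v=fve$. Then $e-v^*v$ and $f-vv^*$ lie in the closure of $M_l(\mathcal N)$. Choose $a=eae\in M_l(\mathcal N)$ with $\|e-v^*v-a\|<1$. Then $b=v^*v+a$ is invertible in $eM_l(\mathcal L)e$. The element $w=b^{-1}v^*$ satisfies $w=ewf$ and $wv\equiv e$ modulo $M_l(\mathcal N)$.

In the same way there is $w'=ew'f$ with $vw'\equiv f$. Thus $w\equiv wvw'\equiv w'$, and so $vw\equiv f$. The trace property now gives the usual index formula
$$
\tau(e_k)-\tau(f_k)=\tau\big((e_k-w_kv_k)^2\big)-\tau\big((f_k-v_kw_k)^2\big).
$$
Both terms on the right are $o(\Delta)$, since $|\tau(xy)|\le\|x\|_2\|y\|_2$. ∎

### 5.2. Ideals attached to the flag

Let $\mathcal A\subset\mathcal B$ be the unital $C^*$-algebra generated by the constant sequence $Q$ and the projections $1_P=(1_{P_k})$ with $P$ admissible.

Conjugation by the sequence of translations by $\varepsilon_ju_j$ is an inner automorphism of $\mathcal B$. It restricts to an automorphism $\alpha_j$ of $\mathcal A$, with
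$$
\alpha_j(Q)=Q,\qquad\alpha_j(1_P)=1_{P+\varepsilon_ju_j}.
$$

For a fixed unit vector $\nu$, call an admissible $P$ *$(j,\nu)$-thin* if its width in the direction $\nu$ is $O(\varepsilon_j)$. Define closed two-sided ideals of $\mathcal A$ as follows.

* $I_j$ is generated by all $1_P$ such that $P$ is $(j,\nu)$-thin for some $\nu\in U_j\setminus U_{j-1}$.
* $I_j'$ is generated by all $1_P$ such that $P$ is $(j,\nu)$-thin for some $\nu\notin U_j$.
* $J_0=\mathcal A$, $\ J_j=J_{j-1}\cap I_j$, and $J_j'=J_{j-1}\cap I_j'$.

Translations preserve widths, so all these ideals are invariant under every $\alpha_i$. Recall that in a $C^*$-algebra a finite sum of closed ideals is closed, and a finite intersection of closed ideals is the closed span of their product.

**Lemma 9.** *For $1\le j\le m$ we have $J_j\cap J_j'=0$, and*
$$
\alpha_j(a)-a\in J_j\oplus J_j'\qquad\text{for all }a\in J_{j-1}.
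$$

*Proof.* The ideal $J_j\cap J_j'$ is the closed span of $I_1\cdots I_jI_j'$. It is therefore the closed span of words that contain an $(i,\nu_i)$-thin factor with $\nu_i\in U_i\setminus U_{i-1}$ for each $i\le j$, and a $(j,\nu')$-thin factor with $\nu'\notin U_j$. The vectors $\nu_1,\dots,\nu_j,\nu'$ are linearly independent. By Lemma 7 and (7), such a word satisfies
$$
\|W_k\|_2^2\le C(\log k)^C\Delta/k=o(\Delta).
$$
So it is zero in $\mathcal B$, which proves the first assertion.

Next let $P$ be as in (5) and put $P'=P+\varepsilon_ju_j$. Then
$$
P_k\setminus P_k'\subset\bigcup_{\nu\in N,\ \nu\cdot u_j\ne0}P_k\cap\{x:\ x\cdot\nu\ge c_{\nu,k}-\varepsilon_j\}.
$$
Each set on the right forms an admissible $(j,\nu)$-thin sequence, and $\nu\notin U_{j-1}$ because $\nu\cdot u_j\neq0$. Its indicator therefore lies in $I_j$ or in $I_j'$. The projection $1_P-1_P1_{P'}$ is dominated by the sum of these indicators, so it lies in $I_j+I_j'$. By symmetry, so does $1_{P'}-1_P1_{P'}$.

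Thus $\alpha_j$ fixes every generator of $\mathcal A$ modulo $I_j+I_j'$. Hence $\alpha_j(a)-a\in I_j+I_j'$ for all $a\in\mathcal A$. If $a\in J_{j-1}$, this difference lies in $J_{j-1}\cap(I_j+I_j')=J_j+J_j'$. ∎

### 5.3. Difference maps

The next lemma is a special case of Cuntz's construction for quasi-homomorphisms [1].

**Lemma 10.** *Let $I$ be a closed ideal of a $C^*$-algebra $J$, and let $\alpha$ be an automorphism of $J$ with $\alpha(a)-a\in I$ for all $a\in J$. There is a homomorphism $\partial:K_0(J)\to K_0(I)$ such that*
$$
\partial[p]=[\alpha(p)-p\alpha(p)]-[p-p\alpha(p)]
$$
*for every projection $p\in J$ that commutes with $\alpha(p)$.*

*Proof.* Let $\mathcal D=\{(a,b)\in J\oplus J:a-b\in I\}$. There is an exact sequence $0\to I\to\mathcal D\to J\to0$, with maps $\iota(x)=(x,0)$ and $(a,b)\mapsto b$. It has two splittings, $s(a)=(a,a)$ and $s'(a)=(\alpha(a),a)$. By split exactness, $\iota_*$ is injective and $s'_*-s_*$ takes values in its image. Put $\partial=\iota_*^{-1}(s'_*-s_*)$.

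Let $p_0=p\alpha(p)$. The projections $\alpha(p)-p_0=\alpha(p)(\alpha(p)-p)$ and $p-p_0=p(p-\alpha(p))$ lie in $I$. The formula follows from the orthogonal decompositions in $\mathcal D$
$$
s'(p)=(p_0,p)+(\alpha(p)-p_0,0),\qquad s(p)=(p_0,p)+(p-p_0,0).\qquad∎
$$

By Lemmas 9 and 10, $\alpha_j$ gives a map $\partial_j:K_0(J_{j-1})\to K_0(J_j\oplus J_j')$. Composing with the projection onto the first summand, we obtain homomorphisms
$$
D_j:K_0(J_{j-1})\to K_0(J_j),\qquad1\le j\le m.
$$

Let $R_0=\{0\}$ and $R_j=\sum_{i\le j}[0,\varepsilon_i]u_i$. Suppose $G\subset\Omega$ is a convex polytope whose affine hull is a translate of $U_j^\perp$. Then $G+R_j$ is admissible, and it is $(i,u_i)$-thin for every $i\le j$. Hence it defines a class
$$
\langle G\rangle_j:=[1_{G+R_j}]\in K_0(J_j).
$$
For a facet $F$ of $G$, write $\nu_F$ for its outer unit normal within the affine hull of $G$.

**Lemma 11.** *If $G\subset\Omega$ is a convex polytope whose affine hull is a translate of $U_{j-1}^\perp$, then*
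$$
D_j\langle G\rangle_{j-1}=\sum_{F:\ \nu_F=\pm u_j}(\nu_F\cdot u_j)\,\langle F\rangle_j ,
$$
*where $F$ runs over the facets of $G$.*

*Proof.* Almost everywhere on the real line,
$$
1_{[a+\varepsilon,b+\varepsilon]}-1_{[a,b]}=1_{[b,b+\varepsilon]}-1_{[a,a+\varepsilon]}.
$$
Apply this on each line parallel to $u_j$ that meets $G$, and take the orthogonal product with $R_{j-1}$. We get
$$
\alpha_j(1_{G+R_{j-1}})-1_{G+R_{j-1}}=\sum_{F:\ \nu_F\cdot u_j\ne0}\operatorname{sgn}(\nu_F\cdot u_j)\,1_{F+R_j}.\tag{8}
$$

Each prism $F+R_j$ in (8) has facet normals independent of $k$, so it is admissible. It is $(i,u_i)$-thin for $i<j$. It is also $(j,\nu_F)$-thin, since $\nu_F\perp U_{j-1}$. If $\nu_F=\pm u_j$, then $1_{F+R_j}\in J_j$. Otherwise $\nu_F\notin U_j$, and $1_{F+R_j}\in J_j'$.

With $p=1_{G+R_{j-1}}$, the left side of (8) is the difference of the two projections in Lemma 10. So (8) is an integer linear relation among finitely many commuting projections of $J_j\oplus J_j'$. These generate a finite-dimensional commutative algebra, so the same relation holds among their $K_0$ classes. Thus
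$$
\partial_j[p]=\sum_{F:\ \nu_F\cdot u_j\ne0}\operatorname{sgn}(\nu_F\cdot u_j)\,[1_{F+R_j}].
$$
Projecting onto $K_0(J_j)$ gives the result. ∎

### 5.4. Conclusion

By part (a), we can dissect $\Omega$ into finitely many convex polytopes $P^{(i)}$. Then $1_\Omega\in\mathcal A$ and $[1_\Omega]=\sum_i\langle P^{(i)}\rangle_0$.

Since $1_\Omega:\operatorname{Ran}Q\to\operatorname{Ran}1_\Omega$ is invertible, the operator
$$
V=1_\Omega Q\,(Q1_\Omega Q+1-Q)^{-1/2}
$$
satisfies $V^*V=Q$ and $VV^*=1_\Omega$. It belongs to the unital $C^*$-algebra generated by $1_\Omega$ and $Q$. Hence $[1_\Omega]=[Q]$ in $K_0(\mathcal A)$.

But $\alpha_1(Q)=Q$, so $D_1[Q]=0$ by Lemma 10. Applying Lemma 11 repeatedly, we obtain
$$
0=D_m\cdots D_1[1_\Omega]=\sum\sigma_1\cdots\sigma_m\,[1_{G_m+R_m}]\qquad\text{in }K_0(J_m),
$$
where the sum runs over the chains in (1) for all the $P^{(i)}$. The inclusion $J_m\subset\mathcal B$ gives the same relation in $K_0(\mathcal B)$.

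For large $k$ we have $\tau(1_{G_m+R_m})=\Delta\operatorname{vol}_{d-m}(G_m)$. Lemma 8 therefore yields
$$
\Delta\cdot H_{u_1,\dots,u_m}(\Omega)=o(\Delta).
$$
Thus $H_{u_1,\dots,u_m}(\Omega)=0$. Equidecomposability to a cube follows from the theorem of Jessen–Thorup and Sah. This completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

The geometric deductions below are known in the setting of tilings and orthogonal bases; compare [4, 5, 13, 14]. We include them for completeness.

**Proof of Corollary 2.** Let $K$ be a Riesz spectral convex body. By Theorem 1 it is a polytope whose Hadwiger functionals vanish. We use Minkowski's uniqueness theorem [19]: a convex polytope of dimension at least two is determined up to translation by the outer normals and volumes of its facets.

The equations $H_{u_1}(K)=0$ say that $K$ and $-K$ have the same facet normals and volumes. So after a translation $K=-K$.

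If $d=2$, the facets are segments and are symmetric. Let $d\ge3$, and let $F$ be a facet with outer normal $u_1$. For a unit vector $v\perp u_1$, let $a(v)$ be the $(d-2)$-volume of the facet of $F$ with outer normal $v$, or $0$ if there is none. The facet of $K$ opposite to $F$ is $-F$. Hence, for every unit vector $u_2\perp u_1$,
$$
0=H_{u_1,u_2}(K)=\big(a(u_2)-a(-u_2)\big)-\big(a(-u_2)-a(u_2)\big).
$$
So $a$ is even, and $F$ is centrally symmetric by Minkowski's theorem.

For $d\le3$ it follows that all faces of $K$ are centrally symmetric, so $K$ is a zonotope. Conversely, zonotopes are Riesz spectral by [2]. ∎

**Proof of Corollary 3.** Theorem 1 gives (i)⇒(ii), and (iii)⇒(i) is proved in [6, 9].

Assume (ii). After a dilation, $\Omega$ is dissected into convex polytopes $P$ with vertices in $\mathbb Z^d$. Fix $n\in\mathbb Z^d\setminus\{0\}$. For a face $G$ of such a $P$, let $n_G$ be the orthogonal projection of $n$ onto the linear space parallel to $G$.

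If $n_G=0$, then $e_n=1$ on $G$, because $G$ contains an integer point. So $\int_Ge_n=\operatorname{vol}(G)$, where a vertex has volume $1$. If $n_G\ne0$, the divergence theorem gives
$$
\int_Ge_n=\sum_{F\text{ facet of }G}\frac{\nu_F\cdot n}{2\pi i\,|n_G|^2}\int_Fe_n .
$$
Iterating, we find
$$
\int_Pe_n=\sum\operatorname{vol}(G_m)\prod_{j=1}^m\frac{\nu_j\cdot n}{2\pi i\,\big(|n|^2-\sum_{l<j}(\nu_l\cdot n)^2\big)}.
$$
Here the sum runs over chains of successive facets $P\supset G_1\supset\dots\supset G_m$, with normals $\nu_1,\dots,\nu_m$, stopped at the first $m$ for which $n\in\operatorname{span}(\nu_1,\dots,\nu_m)$.

The product is odd in each $\nu_j$, and the stopping rule does not depend on the signs of the $\nu_j$. The terms with $m=d$ cancel in pairs, corresponding to the two endpoints of an edge. Group the other terms according to the lines $\mathbb R\nu_1,\dots,\mathbb R\nu_m$, and sum over $P$. This expresses $\int_\Omega e_n$ as a linear combination of Hadwiger functionals of $\Omega$, so $\int_\Omega e_n=0$.

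All nonconstant Fourier coefficients of $\sum_{z\in\mathbb Z^d}1_\Omega(x+z)$ therefore vanish. This function is constant almost everywhere, which is (iii).

Finally, let $\Omega$ be convex. Condition (i) implies the stated symmetry by Corollary 2. Conversely, if $\Omega$ and its facets are centrally symmetric, then opposite facets are translates of each other. Their contributions to (1) cancel, so (ii) holds. ∎

**Remark.** Enstad and van Velthoven [3] proved that a set carrying an exponential frame or Riesz sequence at Landau's critical density is Riesz spectral. Theorem 1 therefore also holds under either of these hypotheses.
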